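# Spectral projectors on the three-dimensional torus beyond the decoupling exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that eigenfunctions of the Laplacian on the square three-dimensional torus satisfy $\|u\|_{L^5}\lesssim_\epsilon\lambda^\epsilon\|u\|_{L^2}$. This extends the known range of Bourgain's conjecture from $p\le4$ to $p\le5$. For spectral projectors on windows of width $\delta\ge\lambda^{-1}$, we prove the conjecture of Germain and Rydin Myerson for every $\delta$ when $p\le14/3$, up to an $\epsilon$-loss, and for every $p$ when $\delta\ge\lambda^{-51/100}$, without loss. The main tool is a trilinear level set estimate, in which the frequency scale is chosen by a stopping time. It is complemented by new counts of caps and a new exponential sum bound.

## 1. Introduction

We work on the square torus $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. For $\lambda>1$ and $\lambda^{-1}\le\delta\le1$, let
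$$S=S_{\lambda,\delta}=\{k\in\mathbb Z^3:\ \big||k|-\lambda\big|<\delta\},$$
and let $P_{\lambda,\delta}$ be the orthogonal projection onto the functions with Fourier support in $S$.

### 1.1. The conjectures in dimension 3

The first conjecture is due to Germain and Rydin Myerson [GM].

**Conjecture A.** For $2\le p\le\infty$,
$$\|P_{\lambda,\delta}\|_{L^2\to L^p}\lesssim_p(\lambda\delta)^{\frac12-\frac1p}+\lambda^{1-\frac3p}\delta^{\frac12}.$$

In some boundary cases a factor $C_\epsilon\lambda^\epsilon$ has to be allowed, and we then speak of an *$\epsilon$-loss*. The first term comes from focusing on a closed geodesic, and the second from focusing at a point. They agree on the critical curve $\delta=\lambda^{2-p/2}$.

The endpoint $\delta=\lambda^{-1}$ is an older conjecture of Bourgain [B1].

**Conjecture B.** If $-\Delta u=4\pi^2\lambda^2u$ on $\mathbb T^3$, then $\|u\|_{L^p}\lesssim_\epsilon\lambda^\epsilon(1+\lambda^{\frac12-\frac3p})\|u\|_{L^2}$.

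### 1.2. Known results in dimension 3

The following cases of Conjecture A are known.

- The case $\delta=1$ is Sogge's theorem [S].
- For $p\le4$, it holds with $\epsilon$-loss by decoupling [BD, GM]. Pezzi [P] removed the loss for $\delta>\lambda^{-1+\kappa}$.
- For $p=\infty$, it holds with $\epsilon$-loss by the classical bound for sums of three squares. Chamizo and Iwaniec [CI] give a range without loss.
- Germain, Rydin Myerson and Pezzi [GMP] proved it without loss for $\delta>\lambda^{-\gamma_0(p)+\kappa}$, $\kappa>0$, where
$$\gamma_0(p)=\begin{cases}\frac{316-27p}{104(p-2)}&4\le p\le\frac{235}{52},\\[2pt] \max\left(3-\frac p2,\ \frac{224-9p}{158p-444}\right)&\frac{235}{52}\le p<5,\\[2pt] \max\left(\frac12,\ \frac{85p-358}{158p-128}\right)&p\ge5.\end{cases}$$

In particular, no finite $p>4$ was covered for all $\delta$, and no power $\delta=\lambda^{-\beta}$ with $\beta>\frac12$ was covered for all $p$.

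Conjecture B is known for $p\le4$ and $p=\infty$; see [B2]. As explained in [GMP], the additive energy estimates of Mudgal [M] give, for even $p\geq 4$,
$$\|u\|_{L^p}\lesssim_\epsilon\lambda^{\frac12-\frac5{2p}+\frac{3^{2-p/2}}{2p}+\epsilon}\|u\|_{L^2}.$$
The exponent is $\frac19$ at $p=6$, and $\frac1{15}$ at $p=5$ by interpolation.

Recent related work treats fourth moments on algebraic surfaces [JW] and sixth moments on planar curves [CDW, LY, XZ]. The exponents $4$ and $6$ there are the decoupling exponents of those settings. A proof of Bourgain's conjecture on $\mathbb T^2$ has also been announced [V].

### 1.3. New results

**Theorem 1.1.** *Let*
$$\gamma(p)=\begin{cases}1&2\le p\le\frac{14}3,\\[2pt] 3-\frac p2&\frac{14}3<p\le\frac{29}6,\\[2pt] \frac{44-5p}{12(p-2)}&\frac{29}6\le p\le5,\\[2pt] \frac{51}{100}&5<p<6,\\[2pt] \frac{7p-4}{12p}&6\le p\le12,\\[2pt] \frac59&12\le p\le\infty.\end{cases}$$

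1. *Conjecture A holds with $\epsilon$-loss if $\delta\ge\lambda^{-\gamma(p)}$.*
2. *If $\kappa>0$ and $p\notin\{\frac{14}3,5\}$, it holds without loss for $\delta\ge\lambda^{-\gamma(p)+\kappa}$, with a constant depending on $p$ and $\kappa$.*
3. *If $\delta\ge\lambda^{-51/100}$, it holds without loss for every $p\in[2,\infty]$.*

We have $\gamma(p)>\gamma_0(p)$ for every $p>4$, except on $(\frac{14}3,\frac{29}6]$, where the two agree. For instance, at $p=\frac{14}3$ the range $\delta\ge\lambda^{-2/3}$ becomes the full range $\delta\ge\lambda^{-1}$. That gain comes from the next theorem.

**Theorem 1.2.** *For $\lambda^{-1}\le\delta\le1$,*
$$\|P_{\lambda,\delta}\|_{L^2\to L^5}\lesssim_\epsilon\lambda^\epsilon(\lambda\delta)^{2/5}.$$
*Consequently, Conjecture B holds for $2\le p\le5$. For $p\ge5$, eigenfunctions satisfy $\|u\|_{L^p}\lesssim_\epsilon\lambda^{\frac12-\frac5{2p}+\epsilon}\|u\|_{L^2}$.*

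### 1.4. Organization of the paper

*Section 3* counts repeated differences in $S$, and caps with many points. For rank 1 caps on the square torus, it obtains the upper bound suggested in [GMP], up to $\lambda^\epsilon$.

*Section 4* proves Theorem 1.2. It combines trilinear restriction [BCT], the high-low method [GMW], and the broad-narrow argument of Bourgain and Guth [BG], which Bourgain [B3] applied to toral eigenfunctions. The additional step is to cut the frequencies into pieces of controlled $\ell^2$ mass, and to estimate the resulting square function arithmetically. These pieces play the role of the cells in incidence geometry.

*Section 5* bounds the kernel of the projector by a sixth moment argument. This is inserted into the height splitting of [BHS, P, GMP], with a window that varies with the height.

*Section 6* removes the $\epsilon$-loss for the richest caps, by a variant of the bilinear argument of [P, GMP].

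*Section 7* proves Theorem 1.1, and the *appendix* records a consequence for additive energies.

### 1.5. Limitations of the different methods

Neither conjecture is proved in full. In particular, Conjecture B remains open for $5<p<\infty$. Our arguments use the arithmetic of $|k|^2$, and we claim nothing for irrational tori.

*Trilinear restriction* yields the exponent $5=3+2$, where $3$ is the trilinear exponent and $2$ comes from a variance. Reaching $6$ in this way would need a better tail bound for the square function. The gap between $\frac{14}3$ and $5$ arises because Theorem 1.2 has $(\lambda\delta)^{2/5}$ where, for $\delta\le\lambda^{-1/2}$, Conjecture A has $(\lambda\delta)^{3/10}$.

*Exponential sums* give us a nontrivial kernel bound only for $\delta>\lambda^{-5/9}$.

## 2. Notations

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. We write $A\lessapprox B$ if $A\le C_\epsilon\lambda^\epsilon B$ for all $\epsilon>0$. We put $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. We assume that $\lambda$ is large, and set
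$$H=\lambda\delta\ge1.$$
On $S$, the integer $|k|^2$ takes $O(H)$ values, so $|S|\lessapprox\lambda H$.

For $A\subset S$, let $\Lambda_p(A)$ be the supremum of $\|f\|_{p}/\|f\|_{2}$ over $f\neq0$ with Fourier support in $A$. Thus $\|P_{\lambda,\delta}\|_{L^2\to L^p}=\Lambda_p(S)$ and $\Lambda_\infty(A)=|A|^{1/2}$. Let also
$$r(A)=1+\max_{h\ne0}|A\cap(A+h)|.$$

A *cap* $\theta$ is the intersection of $S$ with a cube of a fixed grid of side $\sqrt H$. It lies in a box of dimensions $O(\delta)\times O(\sqrt H)\times O(\sqrt H)$, whose short side is parallel to any chosen $k\in\theta$. In particular $|\theta|\lesssim H$. The *rank* of $\theta$ is the dimension of its affine span.

If $A$ has at most $\nu$ points in each cap, decoupling [BD] gives $\Lambda_4(A)^4\lessapprox\nu$; see [GM]. Hence
$$\Lambda_p(A)^p\lessapprox\nu\,|A|^{\frac{p-4}2}\qquad(4\le p<\infty).\tag{2.1}$$

## 3. Counting caps with many points

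### 3.1. Repeated differences

**Lemma 3.1.** *We have $r(S)\lessapprox H^2$.*

*Proof.* Fix $h\ne0$ with $|h|\lesssim\lambda$, say with $h_3\neq0$. If $k,k-h\in S$, then $n=|k|^2$ and $c=k\cdot h$ each take $O(H)$ values. Given these values,
$$h_3^2(k_1^2+k_2^2)+(c-h_1k_1-h_2k_2)^2=h_3^2n.$$
Completing squares maps the solutions injectively to integer solutions of $U^2+DV^2=N$, where $D\ge1$ and $|N|\le\lambda^{O(1)}$ are integers. By the divisor bound in $\mathbb Q(\sqrt{-D})$, there are $\lessapprox1$ such solutions, uniformly in $D$. ∎

For the rest of this section, $\delta\le\lambda^{-1/3}$. The convex hull of a rank 3 cap has volume $\gtrsim|\theta|$, so
$$|\theta|\lesssim\lambda\delta^2\qquad\text{if $\theta$ has rank 3}.\tag{3.1}$$
For $\nu\ge2$ and $i=1,2$, let $\mathcal N^i_\nu$ be the number of rank $i$ caps with $\nu\le|\theta|<2\nu$.

### 3.2. Bound for rank 1 caps

We use a bound going back to Venkov and Pall; see [ELMV, Proposition 3.4]. Suppose that $ax^2+bxy+cy^2$ is a nondegenerate integral form, and that $q^2$ is the largest square dividing $\gcd(a,b,c)$. Then
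$$\#\{(k,u)\in\mathbb Z^3\times\mathbb Z^3:\ |k|^2=a,\ 2k\cdot u=b,\ |u|^2=c\}\lesssim_\epsilon q\max(|a|,|b|,|c|)^\epsilon.\tag{3.2}$$

**Proposition 3.2.** *We have $\mathcal N^1_\nu\lessapprox H^3\nu^{-4}$.*

*Proof.* Let $u$ be a primitive vector along such a cap. Its extreme points are $k_0$ and $k_0+tu$, with $t\gtrsim\nu$ and $t|u|\lesssim\sqrt H$. Expanding $|k_0+tu|^2-|k_0|^2=O(H)$ gives $|k_0\cdot u|\lesssim H/t$. So every point $k$ of the cap satisfies
$$|k|^2=\lambda^2+O(H),\qquad|k\cdot u|\lesssim H/\nu,\qquad|u|^2\lesssim H/\nu^2.$$
The vectors $k,u$ are independent, since $H\le\lambda^{2/3}$.

Sum (3.2) over these ranges, bounding $q$ by the largest integer $q(c)$ whose square divides $c$. Since $\sum_{c\le T}q(c)\lesssim T\log2T$, there are $\lessapprox H^3\nu^{-3}$ pairs $(k,u)$. Each cap accounts for at least $\nu$ of them. ∎

### 3.3. Bound for rank 2 caps

A rank 2 cap spans a plane $\Pi=\{\xi:\xi\cdot w=c\}$, where $w\in\mathbb Z^3$ is primitive and $c\ge0$ is an integer. The geometric bounds and the cap count in the next lemma are essentially those of [GM, GMP].

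**Lemma 3.3.** *Consider the rank 2 caps with at least $H/X$ points.*

1. *For such a cap, the angle $\phi$ between $w$ and any point of the cap satisfies*
$$|w|\lesssim X,\qquad\phi\lesssim\frac X{|w|}\sqrt{\frac\delta\lambda},\qquad\big|c-\lambda|w|\big|\lesssim\frac{\delta X^2}{|w|}.$$
2. *There are $O(X^2/|w|^2)$ such caps with a given $w$, and $O(X^3)$ in total.*
3. *If $X\le\sqrt H$ and $\delta X^2$ is sufficiently small, then $w$ determines $\Pi$, and $|S\cap\Pi|\lesssim H$.*

*Proof.* The lattice $\mathbb Z^3\cap w^\perp$ has covolume $|w|$. By Pick's theorem, the convex hull of the cap has area $\gtrsim|w|H/X$. This hull has diameter $O(\sqrt H)$ and lies in a strip of width $O(\delta/\phi)$, which gives the first two bounds. The third follows from $c=|k||w|\cos\phi$.

The caps with a given $w$ lie within $O(\sqrt H\,X/|w|)$ of $\lambda w/|w|$. Counting them and summing over $w$ gives part 2.

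In part 3, the integer $c$ is determined by part 1. The plane cuts the real shell in a disc or annulus of area $O(H)$ and outer radius $O(X\sqrt H)$. Such a set contains $O(H+X\sqrt H)$ points that are $1$-separated. ∎

Proposition 3.2 and Lemma 3.3 together give
$$\nu(\mathcal N^1_\nu+\mathcal N^2_\nu)\lessapprox H^3\nu^{-2}.\tag{3.3}$$
To follow the critical curve past $p=5$, we also use that $\lambda|w|$ must be close to an integer.

**Proposition 3.4.** *If $X=H/\nu$ satisfies $\lambda^{3/25}\le X\le\lambda^{1/2}$, then $\mathcal N^2_\nu\lessapprox\delta X^4+X^{74/25}$.*

*Proof.* By Lemma 3.3, the vectors with $|w|\lesssim X^{24/25}$ contribute $O(X^{74/25})$. Consider those with $|w|\sim W$, where $X^{24/25}\le W\lesssim X$, and put $Y=W^2$. Then $d=|w|^2\sim Y$ satisfies $\|\lambda\sqrt d\|\lesssim\delta X^2/W$. By the Erdős–Turán inequality, the number of such $d$ is
$$\lesssim\delta X^2W+Y^{49/50}+\sum_{1\le j\le Y^{1/50}}\frac1j\Big|\sum_{d\sim Y}e(j\lambda\sqrt d)\Big|.$$

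Heath-Brown [HB, Theorem 1] proved that if $l\ge3$ and $|F^{(l)}|\sim\mu$ on an interval $I$ of length $Y$, then
$$\Big|\sum_{d\in I} e(F(d))\Big|\lesssim_{l,\epsilon}Y^{1+\epsilon}\Big(\mu^{\frac1{l(l-1)}}+Y^{-\frac1{l(l-1)}}+Y^{-\frac2{l(l-1)}}\mu^{-\frac2{l^2(l-1)}}\Big).$$
In our case $\mu=j\lambda Y^{1/2-l}$. Since $Y\lesssim\lambda\le Y^{625/144}$, we have $Y^{3/2}\lesssim j\lambda Y^{1/2}\le Y^5$. We can therefore choose $l\in\{3,4,5,6\}$ with $Y^{-2}\le\mu\le Y^{-1}$, and the sum over $d$ is $\lessapprox Y^{29/30}$.

So there are $\lessapprox\delta X^2W+W^{49/25}$ values of $d$. Each gives $\lessapprox W$ vectors $w$, and each $w$ gives $O(X^2/W^2)$ caps. It remains to sum over dyadic $W\lesssim X$. ∎

## 4. The approach by trilinear restriction

This section proves the following estimate, valid for all $\lambda^{-1}\le\delta\le1$.

**Proposition 4.1.** *For $A\subset S$ and $5\le p\le6$,*
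$$\Lambda_p(A)^p\lessapprox r(A)\,|A|^{\frac{p-5}2}+\sup_{\xi\in\mathbb R^3}\Lambda_p\big(A\cap B(\xi,H)\big)^p.$$

*Proof of Theorem 1.2.* Take $A=S$ and $p=5$. The first term is $\lessapprox H^2$ by Lemma 3.1. A ball of radius $H$ contains $O(H^2)$ points of $S$, so by (2.1) the second term is $\lessapprox H\cdot H$. For eigenfunctions, take $\delta=\lambda^{-1}$ and interpolate with $\Lambda_2=1$ and $\Lambda_\infty\lessapprox\lambda^{1/2}$. ∎

### 4.1. Rescaling

We use two published estimates.

*Trilinear restriction* [BCT]. Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\mathbb R^3$ be smooth graphs of bounded diameter and bounded $C^2$ norm, whose unit normals always satisfy $|\det(n_1,n_2,n_3)|\ge c$. If $\sigma\le1$ and $\widehat{G_j}$ is supported within $O(\sigma)$ of $\Sigma_j$, then
$$\int_{|y|\le1/\sigma}|G_1G_2G_3|\,dy\lesssim_{c,\epsilon}\sigma^{\frac32-\epsilon}\prod_j\|G_j\|_{L^2(\mathbb R^3)}.\tag{4.1}$$

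*Planar decoupling* ([BD], after parabolic rescaling). Take boundedly overlapping arcs of length $\sim s$ on the unit circle, all inside an arc of length $O(Ks)$. If $\widehat{G_i}$ is supported within $O(s^2)$ of the $i$th arc and $2\le p\le6$, then
$$\Big\|\sum_iG_i\Big\|_{L^p(\mathbb R^2)}\lesssim_\epsilon K^\epsilon\Big(\sum_i\|G_i\|_{L^p(\mathbb R^2)}^2\Big)^{1/2}.\tag{4.2}$$

Splitting $A$ into six pieces, we may assume that $k_3\ge\max(|k_1|,|k_2|)$ on $A$. Put $\omega(\xi)=(\xi_1,\xi_2)/\xi_3$. For a dyadic square $\tau$ meeting $[-1,1]^2$, let $A_\tau=\{k\in A:\omega(k)\in\tau\}$, and let $f_\tau$ be the part of $f$ with frequencies in $A_\tau$.

Fix a small dyadic constant $\rho_0$ and a large dyadic constant $K$. Let $\tau$ have side $\rho$, where
$$K\delta\le\rho\le\rho_0.$$
Let $L$ be the symmetric linear map which multiplies by $(\lambda\rho^2)^{-1}$ along the ray over the centre of $\tau$, and by $(\lambda\rho)^{-1}$ on the orthogonal plane. It sends the part of $\lambda\mathbb S^2$ over $\tau$ to a surface $\Sigma$ which, up to a rigid motion, is a bounded piece of the graph of
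$$\zeta\mapsto\rho^{-2}\big(1-\sqrt{1-\rho^2|\zeta|^2}\big).$$
These graphs are smooth uniformly in $\rho$. For $k\in A_\tau$,
$$\big|Lk-L(\lambda k/|k|)\big|\lesssim\frac\delta{\lambda\rho^2}\le\frac1{\lambda\rho}.\tag{4.3}$$

Call three subsquares $\tau_1,\tau_2,\tau_3\subset\tau$ of side $\rho/K$ *transverse* if every triangle with one vertex in each has area at least $(\rho/K)^2$. The vector $L^{-1}\xi$ is normal to $\Sigma$ at $L\xi$ and has length $\sim\lambda^2\rho^2$, while $\det L^{-1}=\lambda^3\rho^4$. Hence unit normals over transverse squares have determinant $\gtrsim K^{-2}$.

Finally, fix a Schwartz function $\psi$ on $\mathbb R^3$ with $|\psi|\ge1$ on $B(0,1)$ and $\widehat\psi$ supported in $B(0,1)$.

### 4.2. A trilinear level set estimate

**Lemma 4.2.** *Let $\tau_1,\tau_2,\tau_3\subset\tau$ be transverse. If $f_j$ has Fourier support in $A_{\tau_j}$ and $\|f_j\|_2\le1$, then for $\alpha\ge1$,*
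$$\big|\{x\in\mathbb T^3:\min_j|f_j(x)|>\alpha\}\big|\lesssim_{K,\epsilon}\lambda^\epsilon\,r(A)\,\alpha^{-5}.$$

*Proof.* *Step 1: the stopping time.* We use dyadic squares with side between $\lambda^{-1}$ and $\rho/K$. There are at most $\ell\sim\log\lambda$ possible sides. Put
$$\mu=C_0\ell^2\alpha^{-2},$$
where $C_0$ is a large absolute constant. If $\mu\ge1$ the lemma is trivial, so assume $\mu<1$.

Call a square $Q\subset\tau_j$ *heavy* if $\|f_{j,Q}\|_2^2>\mu$, and *light* otherwise. There are at most $1/\mu$ heavy squares of each side, hence at most $4/\mu$ maximal light squares of each side. Let $f_j^s$ be the sum of the $f_{j,Q}$ over the maximal light squares of side $s$.

The frequencies of $f_j-\sum_sf_j^s$ lie in heavy squares of the smallest side, and each of these carries $O(1)$ points of $S$. By Cauchy–Schwarz,
$$\Big\|f_j-\sum_sf^s_j\Big\|_\infty\le C\mu^{-1/2}\le\frac\alpha2.$$
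At the cost of a factor $\ell^3$, it therefore suffices to fix sides $s_1,s_2,s_3$, put $F_j=f_j^{s_j}$, and bound the measure of
$$E=\{x:\min_j|F_j(x)|>\alpha/(2\ell)\}.$$

*Step 2: the square function.* Say that $s=s_1$ is the smallest of the three sides. Define
$$g=\sum_{j=1}^3\ \sum_{Q\text{ of side }s}|F_{j,Q}|^2,\qquad\bar g=\int_{\mathbb T^3}g\le3.$$
Since $F_1$ consists of at most $4/\mu$ pieces, Cauchy–Schwarz gives
$$g\ge\frac\mu4|F_1|^2>\frac{C_0}{16}\qquad\text{on }E.\tag{4.4}$$

On the other hand, $g$ has small variance. Because $s$ is the smallest side, $\|F_{j,Q}\|_2^2\le\mu$ for all $j$ and $Q$. The Fourier coefficient of $g$ at $h\ne0$ is a sum of at most $r(A)$ terms $\widehat{F_j}(k)\overline{\widehat{F_j}(k-h)}$, with $k$ and $k-h$ in the same $A_Q$. Parseval's identity and Cauchy–Schwarz give
$$\|g-\bar g\|_2^2\le r(A)\sum_{j,Q}\|F_{j,Q}\|_2^4\le3\,r(A)\,\mu.\tag{4.5}$$

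*Step 3: local estimates.* Let $\sigma=s/\rho\ge(\lambda\rho)^{-1}$, and set
$$\tilde g(x)=\frac{\sigma^3}{\|\psi\|_2^2}\int_{\mathbb R^3}g(x+Ly)\,|\psi(\sigma y)|^2\,dy.$$
This is an average of translates of $g$, so $\|\tilde g-\bar g\|_2\le\|g-\bar g\|_2$.

Fix $x$, and consider the functions $y\mapsto\psi(\sigma y)F_{j,Q}(x+Ly)$. By (4.3), their Fourier transforms are supported in boundedly overlapping balls of radius $O(\sigma)$, centred on the part of $\Sigma$ over $\tau_j$. Applying Bernstein's inequality to each of them and summing, we get
$$g(x+Ly)\le C_1\tilde g(x)\qquad(|y|\le1/\sigma),\tag{4.6}$$
with $C_1$ absolute. By almost orthogonality, $G_j(y)=\psi(\sigma y)F_j(x+Ly)$ satisfies $\|G_j\|_2^2\lesssim\sigma^{-3}\tilde g(x)$. So (4.1) gives
$$\sigma^3\int_{|y|\le1/\sigma}|F_1F_2F_3|(x+Ly)\,dy\lesssim_{K,\epsilon}\lambda^\epsilon\,\tilde g(x)^{3/2}.\tag{4.7}$$

*Step 4: conclusion.* Take $C_0\ge96C_1$. Suppose that $x+Ly\in E$ for some $|y|\le1/\sigma$. Then (4.4) and (4.6) give $\tilde g(x)\ge6\ge2\bar g$, and therefore $\tilde g(x)^{3/2}\le4|\tilde g(x)-\bar g|^2$. Using translation invariance on the torus, then (4.7) and (4.5),
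$$\Big(\frac\alpha{2\ell}\Big)^3|E|\lesssim\int_{\mathbb T^3}\sigma^3\!\int_{|y|\le1/\sigma}\big(\mathbf 1_E|F_1F_2F_3|\big)(x+Ly)\,dy\,dx\lesssim_{K,\epsilon}\lambda^\epsilon\|\tilde g-\bar g\|_2^2\lesssim\lambda^\epsilon r(A)\mu.$$
Since $\mu\sim\ell^2\alpha^{-2}$, the lemma follows. ∎

### 4.3. Proof of Proposition 4.1

Let $\mathbf M(\rho)$ be the maximum of $\Lambda_p(A_\tau)$ over squares of side $\rho$, and put $T^p=r(A)|A|^{(p-5)/2}$. We claim that for $K\delta\le\rho\le\rho_0$,
$$\mathbf M(\rho)\le C_\epsilon K^\epsilon\,\mathbf M(\rho/K)+C_{K,\epsilon}\lambda^\epsilon\,T.\tag{4.8}$$
Granting this, choose $K$ with $C_\epsilon\le K^\epsilon$, and iterate from $\rho_0$ until $\rho<K\delta$. This takes at most $\log\lambda/\log K$ steps, so the accumulated factor is at most $\lambda^{2\epsilon}$. At the last scale, each $A_\tau$ is covered by $O_K(1)$ balls of radius $H$. This gives the proposition.

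To prove (4.8), let $f$ have Fourier support in $A_\tau$, with $\|f\|_2=1$. Let $\varpi(y)$ be the probability density proportional to $|\psi(y/K^2)|^p$, and define
$$N_x(F)=\Big(\int_{\mathbb R^3}|F(x+Ly)|^p\varpi(y)\,dy\Big)^{1/p},\qquad\text{so that}\quad\int_{\mathbb T^3}N_x(F)^p\,dx=\|F\|_p^p.$$
Let $\tau'$ run over the $K^2$ subsquares of $\tau$ of side $s=\rho/K$. For a given $x$, call $\tau'$ *significant* if $N_x(f_{\tau'})$ is at least $K^{-2}$ times the largest of these norms. The other squares together contribute at most $\max_{\tau'}N_x(f_{\tau'})$ to $N_x(f)$.

Choose two significant squares whose centres are farthest apart. Either all significant centres lie within $100s$ of a line through these two centres, or a third significant square forms a transverse triple with them.

*The narrow case.* In the first alternative, the line corresponds under $\omega$ to a plane $v^\perp$ through the origin, with $|v|=1$. For significant $\tau'$, the function $z\mapsto\psi(K^{-2}L^{-1}z)f_{\tau'}(x+z)$ has Fourier support in $A_{\tau'}+L^{-1}B(0,K^{-2})$. Since $s\ge\delta\ge\lambda^{-1}$, we have $\delta\le\lambda s^2$. So on this set,
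$$|\xi|=\lambda(1+O(s^2)),\qquad|\xi\cdot v|\lesssim\lambda s,\qquad\operatorname{dist}(\omega(\xi),\tau')\lesssim s.$$
The projections of these sets to $v^\perp$ thus lie within $O(\lambda s^2)$ of the circle of radius $\lambda$. They lie over boundedly overlapping arcs of angle $\sim s$, inside an arc of angle $O(Ks)$. We apply (4.2) in each plane parallel to $v^\perp$, and then Minkowski's inequality, to get
$$N_x(f)\lesssim_\epsilon K^\epsilon\Big(\sum_{\tau'}N_x(f_{\tau'})^2\Big)^{1/2}.$$
The $L^p_x$ norm of the square root is at most $(\sum_{\tau'}\|f_{\tau'}\|_p^2)^{1/2}\le\mathbf M(\rho/K)$.

*The broad case.* In the second alternative, $N_x(f)\le K^4\min_jN_x(f_{\tau_j})$ for one of $O_K(1)$ transverse triples. Fix such a triple.

Bernstein's inequality gives $|f_{\tau_j}(x+Ly)|^p\varpi(y)\lesssim N_x(f_{\tau_j})^p$ for all $y$. Also, the region $|y|>\lambda^\epsilon$ contributes $o(1)$ to $N_x(f_{\tau_j})^p$, because $\|f_{\tau_j}\|_\infty\lesssim\lambda$. It follows that if $N_x(f_{\tau_j})>2\alpha\ge2$, then
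$$\big|\{|y|\le\lambda^\epsilon:\ |f_{\tau_j}(x+Ly)|>\alpha\}\big|\gtrsim1.$$
Apply Lemma 4.2 to the translates $f_{\tau_j}(\cdot+Ly_j)$, and integrate over $|y_1|,|y_2|,|y_3|\le\lambda^\epsilon$. This gives
$$\big|\{x:\min_jN_x(f_{\tau_j})>2\alpha\}\big|\lesssim_{K,\epsilon}\lambda^{10\epsilon}\,r(A)\,\alpha^{-5}.$$
Since $N_x(f_{\tau_j})\le|A|^{1/2}$, integration in $\alpha$ bounds the $L^p_x$ norm of the minimum by $C_{K,\epsilon}\lambda^{O(\epsilon)}T$. This proves (4.8). ∎

## 5. The approach by exponential sums

### 5.1. A sixth moment argument

At $M=\lambda^{1/2}$, the next bound saves $M^{1/6}$ over the trivial one. The estimate of Guo [G] used in [GMP] saves $M^{6/47}$. As in work on the sphere problem [CI], we merge two coordinates into one variable, which here is real.

**Proposition 5.1.** *Let $a\in C_c^\infty(\mathbb R^3\setminus\{0\})$ and $1\le M\lesssim\lambda^{2/3}$. Uniformly in $x\in\mathbb R^3$,*
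$$\Big|\sum_{y\in x+\mathbb Z^3}a(y/M)\,e(\lambda|y|)\Big|\lessapprox\lambda^{1/6}M^{5/2}.$$

*Proof.* *Step 1: reduction to short sums.* We may assume that $M$ is large. Every $y$ satisfies $y\cdot n\ge\sqrt{2/5}\,|y|$ for some $n$ among the signed coordinate vectors and the vectors $\frac13(\pm1,\pm2,\pm2)$. Indeed, if $y_i^2<\frac25|y|^2$ for all $i$, then $y_i^2>\frac15|y|^2$ for all $i$, and one of the latter vectors works.

The vectors $(1,2,2)$, $(2,1,-2)$, $(2,-2,1)$ generate a copy of $3\mathbb Z^3$ inside $\mathbb Z^3$. Use a partition of unity and, where needed, split into cosets of this sublattice or of its reflections. This changes $\lambda$ and $M$ by constant factors, and allows us to assume that $y_3\ge\sqrt{3/8}\,|y|$ on the support of $a$.

Put $u=y_1^2+y_2^2$ and $D=\lfloor c\sqrt M\rfloor$, with $c$ a small constant. Cut the range of $y_3$ into $O(M/D)$ blocks $y_3=b+t$, $1\le t\le D$, where $b\sim M$. In each block $u\le\frac74b^2$. After Fourier inversion on $a$, it suffices to bound $\sum_{y_1,y_2}|F(u)|$ over this range, where
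$$F(u)=\sum_{t=1}^Dc_t\,e\Big(\lambda\sqrt{u+(b+t)^2}-\lambda\sqrt{u+b^2}\Big),\qquad|c_t|\le1.$$

*Step 2: the sixth moment.* We claim that
$$\int_0^{1.8b^2}|F(u)|^6\,du\lessapprox M^2D^3.\tag{5.1}$$
Substitute $u=b^2v$, insert a smooth majorant supported in $-\frac12\le v\le1.9$, and expand. Each tuple $(t_1,\dots,t_6)$ gives an integral in $v$ with phase $(\lambda/b)\Psi(v)$, where
$$\Psi(v)=b^2\sum_i\pm\sqrt{v+(1+t_i/b)^2},$$
with three signs of each kind. Put $s_j=\sum_i\pm t_i^j$. Taylor's formula gives
$$\Psi'=b\,s_1G_1+s_2G_2+b^{-1}s_3G_3+O(c^4),$$
where the error bound holds in every $C^N$ norm, and
$$G_1=-\frac1{2(1+v)^{3/2}},\qquad G_2=\frac{2-v}{4(1+v)^{5/2}},\qquad G_3=\frac{3v-2}{4(1+v)^{7/2}}.$$
On our interval $G_1$ and $G_2$ do not vanish. Neither does the Wronskian of $G_2$ and $G_3$, since
$$\Big(\frac{G_3}{G_2}\Big)'=\frac{3v^2-4v+8}{(1+v)^2(2-v)^2}>0.$$

Note that $|s_2|\lesssim c^2M$ and $|s_3|/b\lesssim c^2D$. If $s_1\ne0$, the first term of $\Psi'$ dominates. If $s_1=0$ and $|s_2|>D$, the second does. In both cases repeated integration by parts bounds the integral by $O(\lambda^{-10})$, because $\lambda/b\gtrsim\lambda^{1/3}$.

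Now let $s_1=0$ and $1\le|s_2|\le D$, and put $Z=|s_2|+|s_3|/b$. The Wronskian condition gives $|\Psi'|+|\Psi''|\sim Z$, while $|\Psi'''|\lesssim Z$. By van der Corput's lemma on $O(1)$ subintervals, the integral is $O\big((\lambda|s_2|/M)^{-1/2}\big)$.

The number of tuples with given $s_1,s_2$ is at most the classical mean value
$$\int_{\mathbb T^2}\Big|\sum_{t\le D}e(z_1t+z_2t^2)\Big|^6dz\lessapprox D^3.$$
Including $s_1=s_2=0$, the left side of (5.1) is thus $\lessapprox M^2D^3\big(1+(DM/\lambda)^{1/2}\big)$. This proves (5.1), since $DM\lesssim\lambda$.

Differentiating $F$ multiplies each term by $\lambda D/M^2\gtrsim1$ and by a uniformly smooth function of $v$. So (5.1) also holds for $(M^2/\lambda D)F'$. On a unit interval, $\sup|F|^6\lesssim\int(|F|^6+|F|^5|F'|)$. Hence
$$\sum_{0\le j\le\frac74b^2}\ \sup_{[j,j+1]}|F|^6\lessapprox\lambda D^4.\tag{5.2}$$

*Step 3: the spacing of $u$.* Let $n_j$ be the number of $(y_1,y_2)$ with $u\in[j,j+1)$, and put $\vartheta_i(z)=\sum_{|y_i|\lesssim M}e(zy_i^2)$. A Fejér majorant gives
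$$\sum_jn_j^2\lesssim\int_{-1}^1|\vartheta_1\vartheta_2|^2\,dz.$$
By Weyl differencing, $|\vartheta_i(z)|^2\lesssim\sum_{|h|\lesssim M}\min(M,\|2hz\|^{-1})$, uniformly in $x$. Summing Fejér kernels of dyadic degrees majorizes $\min(M,\|\cdot\|^{-1})$ by a trigonometric polynomial of degree $O(M)$, with coefficients $O(\log M)$. So the divisor bound gives
$$\sum_jn_j^2\lessapprox\#\{hl=h'l':\ |h|,|l|,|h'|,|l'|\lesssim M\}\lessapprox M^2.$$

As $n_j^{6/5}\le n_j^2$, Hölder's inequality and (5.2) bound each block by $\lessapprox M^{5/3}(\lambda D^4)^{1/6}$. Multiplying by $M/D$ gives the result. ∎

### 5.2. Height splitting with a variable window

**Proposition 5.2.** *Let $\delta\ge\lambda^{-2/3}$. Then*
$$|S|\le C\lambda^2\delta+C_\epsilon\lambda^{\frac76+\epsilon}\delta^{-\frac12}.\tag{5.3}$$
*If $A\subset S$ has at most $\nu\geq1$ points in each cap and $4\le p\le12$, then*
$$\Lambda_p(A)^p\le C\lambda^{p-3}\delta^{\frac p2}+C_\epsilon\lambda^\epsilon\,\nu^{\frac{12-p}8}\lambda^{\frac{17(p-4)}{24}}.\tag{5.4}$$

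*Proof.* *Step 1: the kernel.* Let $\chi\ge0$ be a radial Schwartz function, with $\chi\ge1$ on $B(0,2)$ and $\widehat\chi$ compactly supported. Put $m=\delta^{-2}\chi(\cdot/\delta)*d\sigma_\lambda$, where $d\sigma_\lambda$ is surface measure on $\lambda\mathbb S^2$. Then $m\ge0$, $m\gtrsim1$ on $S$, and
$$\widehat m(y)=2H\,\widehat\chi(\delta y)\,\frac{\sin(2\pi\lambda|y|)}{|y|}.$$
By Poisson summation, the multiplier $m$ has kernel $\Phi(x)=\sum_{y\in x+\mathbb Z^3}\widehat m(y)$ on the torus. Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ carries a smooth cutoff to $|y|\lesssim1$.

The Fourier coefficients of $\Phi_0$ are $O_N\big(\delta(1+||k|-\lambda|)^{-N}\big)$. Sogge's bound $\|P_{\lambda,1}\|_{L^2\to L^q}\lesssim\lambda^{1-3/q}$, $q\ge4$, shows that convolution with $\Phi_0$ has norm $O(\lambda^{2-6/q}\delta)$ from $L^{q'}$ to $L^q$.

For $\Phi_1$, apply Proposition 5.1 on the dyadic ranges $|y|\sim M\lesssim\delta^{-1}$, where the amplitudes are uniformly smooth. This gives
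$$\|\Phi_1\|_\infty\lessapprox\sum_M\frac HM\lambda^{1/6}M^{5/2}\lesssim\lambda^{7/6}\delta^{-1/2}.$$
Since $|S|\lesssim\Phi(0)$, we obtain (5.3).

*Step 2: large heights.* Let $f$ have Fourier support in $S$, with $\|f\|_2=1$. Put $\alpha_\delta=\lambda^{7/12+\epsilon}\delta^{-1/4}$, $E=\{|f|>\alpha_\delta\}$ and $I=\|f\|_{L^q(E)}$, where $4\le q\le12$. If $I\neq0$, the function $G=I^{1-q}f|f|^{q-2}\mathbf 1_E$ satisfies $\|G\|_{q'}=1$ and $\|G\|_1\le I/\alpha_\delta$. So
$$I^2=|\langle f,G\rangle|^2\lesssim\langle\Phi*G,G\rangle\lesssim\lambda^{2-\frac6q}\delta+\|\Phi_1\|_\infty\alpha_\delta^{-2}I^2.$$
For large $\lambda$ the last term can be absorbed, and therefore
$$\int_{|f|>\alpha_\delta}|f|^q\lesssim\lambda^{q-3}\delta^{q/2}.\tag{5.5}$$
With $q=p$, this is the first term of (5.4).

*Step 3: intermediate heights.* Now let $f$ have Fourier support in $A$. If $\lambda^{7/12+\epsilon}\le\alpha\le\alpha_\delta$, then $\alpha=\alpha_{\delta'}$ for some $\delta'\in[\delta,1]$. As $A\subset S_{\lambda,\delta'}$, we may use (5.5) with $\delta'$ and $q=4$. Together with (2.1), this gives
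$$\int_{|f|>\alpha}|f|^4\lesssim_\epsilon\lambda^{9\epsilon}\min\big(\nu,\ \lambda^{17/3}\alpha^{-8}\big).$$
The same holds for $1\le\alpha\le\lambda^{7/12+\epsilon}$, because $\|f\|_4^4\lesssim\lambda$. Finally,
$$\alpha^{p-4}\min\big(\nu,\ \lambda^{17/3}\alpha^{-8}\big)\le\nu^{\frac{12-p}8}\lambda^{\frac{17(p-4)}{24}}.$$
Summing over dyadic $\alpha\in[1,\alpha_\delta]$ proves (5.4). ∎

## 6. Removing the $\epsilon$: handling $A_{\max}$

Let $A_{\max}$ be the union of the rank 2 caps with at least $H^{19/20}$ points.

**Proposition 6.1.** *If $\delta\le\lambda^{-1/3}$ and $4\le p\le6$, then $\Lambda_p(A_{\max})\lesssim H^{\frac12-\frac1p}$.*

*Proof.* Apply Lemma 3.3 with $X=H^{1/20}$. The set $A_{\max}$ lies in $J\lesssim H^{3/20}$ planes, at most one for each $w$, and each plane contains $O(H)$ points of $S$. After splitting into two families to separate $w$ from $-w$, no two planes are parallel.

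Assign each frequency to one plane, and write $f=\sum_if_i$ accordingly. Then $\|f_i\|_p\lesssim H^{1/2-1/p}\|f_i\|_2$.

For $i\ne j$, the frequencies of $f_i$ which contribute to a given Fourier coefficient of $f_i\overline{f_j}$ lie on a line. A line contains $O(\sqrt H)$ points of $S$. Hence
$$\|f_i\overline{f_j}\|_2\lesssim H^{1/4}\|f_i\|_2\|f_j\|_2,\qquad\|f_i\overline{f_j}\|_\infty\lesssim H\|f_i\|_2\|f_j\|_2.$$
Interpolating and summing,
$$\|f\|_p^2\le\sum_{i,j}\|f_i\overline{f_j}\|_{p/2}\lesssim\big(H^{1-\frac2p}+JH^{1-\frac3p}\big)\|f\|_2^2.$$
This suffices, since $J\lesssim H^{1/p}$. ∎

## 7. Proof of the main theorem

Write $\delta=\lambda^{-\beta}$. The case $p\le4$ is covered by [GM, P], and the case $\beta\le0.499$ by [GMP]. We therefore assume $p>4$ and $\beta\ge0.499$.

*Decomposition.* We will choose a threshold $\nu_0$ exceeding a large multiple of $1+\lambda\delta^2$. Let $A_{\rm few}$ be the union of the caps with fewer than $\nu_0$ points. By (3.1), all other caps have rank 1 or 2.

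For $\nu=2^s\nu_0$, $s\geq 0$, let $A^i_\nu$ be the union of the rank $i$ caps with $\nu\le|\theta|<2\nu$ that are not in $A_{\max}$. There are $O(\log\lambda)$ nonempty sets of this kind. For each of them
$$X:=H/\nu\gtrsim H^{1/20},$$
because a rank 1 cap has $O(\sqrt H)$ points. By (2.1) and (3.3),
$$\Lambda_p(A_\nu^i)^p\lessapprox\nu^{5-p}H^{\frac{3(p-4)}2}=X^{p-5}H^{\frac p2-1}.\tag{7.1}$$

### 7.1. The range $0.499\le\beta\le0.51$

By (5.3), $\Lambda_\infty(S)\lesssim\lambda\delta^{1/2}$. Interpolating with this bound and with $\Lambda_2(S)\le1$, it is enough to treat the critical exponent $p=4+2\beta$, uniformly in $\beta$. There the goal is
$$\Lambda_p(S)^p\lesssim B,\qquad B=H^{\frac p2-1}=\lambda^{p-3}\delta^{\frac p2}=\lambda^{1-\beta^2}.$$
Take $\nu_0=\lambda^{0.019}$. Proposition 6.1 handles $A_{\max}$.

*Caps with few points.* The first term of (5.4) is $O(B)$. Up to $\lambda^\epsilon$, the second term divided by $B$ is
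$$\lambda^{0.019(1-\frac\beta4)+\frac{17\beta}{12}+\beta^2-1}.$$
The exponent increases with $\beta$, and is less than $-0.0008$ at $\beta=0.51$.

For each remaining set we save a fixed power of $\lambda$, which pays for the $\epsilon$-losses and the sum over $\nu$.

*Rank 1 caps.* By (2.1) and Proposition 3.2,
$$B^{-1}\Lambda_p(A^1_\nu)^p\lessapprox\nu^{1-3\beta}H^{2\beta-1}\le\lambda^{(1-\beta)(2\beta-1)-0.019(3\beta-1)}.$$
The exponent increases on our range, and equals $-0.00027$ at $\beta=0.51$.

*Rank 2 caps with $X\ge\lambda^{3/25}$.* Here $X\le\lambda^{0.981-\beta}\le\lambda^{1/2}$. By (2.1) and Proposition 3.4,
$$B^{-1}\Lambda_p(A^2_\nu)^p\lessapprox X^{-1-\beta}(\mathcal N_\nu^2)^\beta\lessapprox\lambda^{(3\beta-1)(0.981-\beta)-\beta^2}+X^{1.96\beta-1}.$$
The first exponent is less than $-0.009$ for every real $\beta$. The second is at most $-0.0004$.

*Rank 2 caps with $X\le\lambda^{3/25}$.* We apply Proposition 4.1 to $A=A^2_\nu$, with the exponent $p_1=5.02\ge p$. By Lemma 3.3, $r(A)\lesssim|A|\lesssim HX^2$. Since $H\ge\lambda^{0.49}$,
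$$r(A)|A|^{\frac{p_1-5}2}\lesssim X^{2.02}H^{-\frac12}\,H^{\frac{p_1}2-1}\le\lambda^{-0.002}H^{\frac{p_1}2-1}.$$

Now consider the caps of $A$ that meet a given ball of radius $H$. By Lemma 3.3, their normals $w$ make angles $O(\delta+X\sqrt{\delta/\lambda})=O(\lambda^{-0.499})$ with each other. Distinct primitive vectors of length $O(X)$ make angles $\gtrsim X^{-2}\ge\lambda^{-0.24}$. So these caps share the same $w$, and by part 3 of that lemma they contain $O(H)$ points in total. By (2.1), the second term in Proposition 4.1 is
$$\lessapprox\nu H^{\frac{p_1-4}2}=X^{-1}H^{\frac{p_1}2-1}.$$

Thus $\Lambda_{p_1}(A)\lesssim\lambda^{-c}H^{1/2-1/p_1}$ for an absolute $c>0$. Interpolation with $L^2$ gives a power saving at $p$ as well.

This proves part 3 of Theorem 1.1, and with it the case $5<p<6$ of parts 1 and 2.

### 7.2. The range $\beta\ge0.51$

*The case $4<p\le5$.* Let $\nu_0$ be a large constant. Proposition 6.1 handles $A_{\max}$. The bound (7.1) is $\lessapprox H^{p/2-1}$, and it saves a power of $\lambda$ if $p<5$ and $H\ge\lambda^\kappa$.

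For $A_{\rm few}$, we have three bounds to compare with $H^{p/2-1}$.

- Interpolating $\Lambda_4(A_{\rm few})\lessapprox1$ with Theorem 1.2 gives $\Lambda_p(A_{\rm few})^p\lessapprox H^{2(p-4)}$. This suffices if $p\le\frac{14}3$.
- By (2.1), $\Lambda_p(A_{\rm few})^p\lessapprox(\lambda H)^{(p-4)/2}$. This suffices if $\beta\le3-\frac p2$.
- For $p\ge\frac{29}6$ we have $\gamma(p)\le\frac7{12}$, so (5.4) applies. Its first term is part of the conjecture. Its second term suffices if $\beta\le\frac{44-5p}{12(p-2)}$.

Under the hypotheses of part 2, the relevant comparison saves a power of $\lambda$ depending on $p$ and $\kappa$. This absorbs the $\epsilon$-loss.

*The case $6\le p\le12$.* Let $\nu_0=\lambda^\eta$, with $\eta>0$ small. Here we do not separate $A_{\max}$, and (7.1) remains valid with its caps included. Since $\lambda\delta^2\le1$,
$$\nu^{5-p}H^{\frac{3(p-4)}2}=\nu^{5-p}(\lambda\delta^2)^{\frac{p-6}2}\,\lambda^{p-3}\delta^{\frac p2}\le\lambda^{-\eta}\,\lambda^{p-3}\delta^{\frac p2}.$$
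For $A_{\rm few}$ we use (5.4) and the identity
$$\lambda^{\frac{17(p-4)}{24}}=\lambda^{-\frac p2(\gamma(p)-\beta)}\,\lambda^{p-3}\delta^{\frac p2}.$$
Taking $\eta=\epsilon$ gives part 1. Taking $\eta$ and $\epsilon$ small in terms of $\kappa$ gives part 2.

*The case $p>12$.* Interpolate between $p=12$ and the $L^\infty$ bound from (5.3). The latter is the conjectured bound with $\epsilon$-loss for $\beta\le\frac59$, and without loss for $\beta\le\frac59-\kappa$. This completes the proof of Theorem 1.1. ∎

## Appendix A. Additive combinatorics

Let $E_s(A)$ be the number of solutions of $a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}$ with all $a_i\in A$.

**Corollary A.1.** *If $A\subset\mathbb Z^3\cap\lambda\mathbb S^2$ and $s\ge3$, then $E_s(A)\lesssim_\epsilon\lambda^\epsilon|A|^{2s-\frac52}$. In particular, $E_3(A)\lesssim_\epsilon\lambda^\epsilon|A|^{7/2}$.*

*Proof.* For $f(x)=\sum_{k\in A}e(k\cdot x)$, we have $E_s(A)=\|f\|_{2s}^{2s}\le|A|^{2s-5}\|f\|_5^5$. Apply Theorem 1.2. ∎
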